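# Noetherianity of three-dimensional regular algebras without classification, and noncommutative del Pezzo surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a three-dimensional Artin–Schelter regular algebra, on any number of vertices, is noetherian, Auslander regular and Cohen–Macaulay if its Hilbert function satisfies a Riemann–Roch condition. The proof uses neither point schemes nor a classification. The condition holds for every noncommutative del Pezzo surface, in every degree and for every acyclic helix of vector bundles. We deduce that each of these surfaces has an anticanonical divisor.

## 1. Introduction

### Previous results

Artin and Schelter [AS] conjectured that regular algebras are noetherian domains. In dimension three the following is known.

- For connected graded algebras the conjecture was proved by Artin, Tate and Van den Bergh [ATV1, ATV2] and Stephenson [St]. The corresponding ℤ-algebras for ℙ² and ℙ¹×ℙ¹ are treated in [BP, VdB2]. These proofs go through a classification.
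- For quiver algebras, Reyes and Rogalski [RR1] proved that graded twisted Calabi–Yau algebras of dimension two and finite GK dimension are noetherian. In dimension three this is known for particular constructions; see [GK].
- Abdelgadir, Okawa and Ueda [AOU] define a noncommutative cubic surface as the category qgr *A* of a regular algebra *A* modelled on a helix. They show that a *general* such algebra comes from line bundles on an elliptic curve. The construction from curves is in [OU1], and [OU2] extends the framework to all del Pezzo types. Van den Bergh [VdB1] and Rains [Ra] construct noetherian noncommutative rational surfaces from geometric data.

To my knowledge, beyond ℙ² and ℙ¹×ℙ¹ it was not known that *every* regular algebra of del Pezzo type is noetherian, or that it has an anticanonical divisor. We prove both.

### Statements

Let $A=\bigoplus_{i,j\in I}A_{ij}$ be an algebra over a field $k$ with orthogonal idempotents $e_i$. We assume that $A_{ij}=e_iAe_j$ is finite-dimensional and $A_{ii}=ke_i$. Put $P_i=e_iA$, so that $\operatorname{Hom}(P_j,P_i)=A_{ij}$. Let $S_i$ and $S^i$ be the one-dimensional right and left modules at $i$.

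We call $A$ **regular** if each $S_i$ has a resolution of length three by finitely generated projectives, and there is a permutation $\nu$ of $I$ such that $\operatorname{Ext}^p(S_i,P_j)$ is $k$ for $(p,j)=(3,\nu i)$ and zero otherwise.

We call $A$ **balanced** if there are functions $\deg:I\to\mathbb Z$ and $r:I\to\mathbb Z_{>0}$ with the following properties.

- **(B1)** The fibres of $\deg$ are finite, and $A_{ij}=0$ for $i\ne j$ unless $\deg j>\deg i$.
- **(B2)** Some permutation $\sigma$ of $I$ raises degrees by a constant $L>0$ and preserves $r_i$ and $\dim A_{ij}$.
- **(B3)** Put $\epsilon=1-q$. There is $\eta=\alpha\epsilon^{-3}+\alpha'\epsilon^{-2}$ with $\alpha>0$ such that, for all $i$,
$$\sum_j r_j\dim A_{ij}\,q^{\deg j-\deg i}=r_i\,\eta+O(\epsilon^{-1})\qquad(q\to1^-).$$
The same holds for $A^{\rm op}$ with degree function $-\deg$.

Think of $r_i$ as the rank of $P_i$ and of $-\deg i$ as its slope. Then (B3) gives the two leading terms of Riemann–Roch, and (B1) says that nonzero maps between distinct $P_i$ increase the slope. Being balanced depends only on the numbers $\dim A_{ij}$.

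**Theorem A.** *Let $A$ be regular and balanced.*

1. *All $e_iA$ and $Ae_i$ are noetherian.*
2. *$A$ is Auslander regular and Cohen–Macaulay. Precisely, for every finitely generated $M\neq0$,*
$$\min\{p:\operatorname{Ext}^p(M,A)\ne0\}=3-\operatorname{GKdim}M,\qquad \operatorname{GKdim}\operatorname{Ext}^p(M,A)\le3-p .$$
3. *If $r_j=1$, every nonzero map $P_j\to P_i$ is injective.*

Now let $k$ be algebraically closed of characteristic zero, and let $Z$ be a del Pezzo surface. Let $(E_i)_{i\in\mathbb Z}$ be an acyclic helix of vector bundles of period $\ell$. This means that any $\ell$ consecutive terms form a full exceptional collection, $E_{i-\ell}=E_i\otimes\omega_Z$, and $\operatorname{Ext}^{>0}(E_i,E_j)=0$ for $i\le j$. An algebra **of del Pezzo type** is any regular algebra with $I=\mathbb Z$ such that $A_{ij}=0$ for $j<i$ and $\dim A_{ij}=\dim\operatorname{Hom}(E_{-j},E_{-i})$ for $j\ge i$.

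**Theorem B.** *Every algebra of del Pezzo type is noetherian, Auslander regular and Cohen–Macaulay. It has an automorphism $\theta$ with $\theta(e_i)=e_{i-\ell}$, and elements $g_i\in A_{i-\ell,i}$, such that*
$$g_ia=\theta(a)g_j\qquad(a\in A_{ij})$$
*and every map $g_i:P_i\to P_{i-\ell}$ is injective.*

The regular normal element $g$ is the anticanonical divisor. Theorem B applies to all the algebras of type $\widetilde Q$ in [AOU], however degenerate. Their helix consists of line bundles, so by Theorem A(3) they are also piecewise domains.

**Corollary C.** *Let $R$ be an indecomposable graded twisted Calabi–Yau algebra of dimension three and GK dimension three, with $R_0=k^m$. Suppose that $m=1$, or that $R$ is generated in degree one and the incidence matrix of its quiver is normal. Then $R$ is noetherian, and it is graded Auslander regular and Cohen–Macaulay.*

The second case covers the algebras singled out in [RR2, Theorem 1.3(3)]. The first case is known, but the proof here is independent of the classification. I do not know how to remove the balancing hypothesis, so the question for arbitrary quivers remains open.

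### Method

The ranks of the truncations of a resolution are nonnegative integers, and they behave like second differences of the Hilbert function (§3). This is related to the Castelnuovo functions of [DV]. We use this fact on the right to construct a generic fibre of finite length, and on the left to construct an "ample curve" (§4). Intersecting with that curve bounds torsion, and an induction on rank proves noetherianity (§5). The duality argument in §6 follows [ATV2, §4].

## 2. Preliminaries

In §§2–6, $A$ is regular and balanced. The conclusions of Theorem A descend along field extensions, so we assume that $k$ is infinite.

A *module* is a right module $M=\bigoplus Me_j$ with each $Me_j$ finite-dimensional and $Me_j=0$ for $\deg j\ll0$. Left modules are graded by $-\deg$. A module is *perfect* if it has a finite resolution by finitely generated projectives. Finite-dimensional modules are perfect, and if two terms of a short exact sequence are perfect then so is the third. Put
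$$h_M(q)=\sum_j r_j\dim(Me_j)\,q^{\deg j}.$$

Dualizing the minimal resolution of $S_j$ gives that of $S^{\nu j}$. Hence $A^{\rm op}$ satisfies our hypotheses, and
$$\operatorname{Tor}_p(M,S^{\nu j})=\operatorname{Ext}^{3-p}(S_j,M).$$
So every module has projective dimension at most three, and $\operatorname{Tor}_3$ detects the socle.

Call $M\subset F$ *saturated* if $F/M$ has zero socle. In that case
$$\operatorname{Tor}_p(M,S^j)\hookrightarrow\operatorname{Tor}_p(F,S^j)\qquad(p\ge2).\tag{2.1}$$
The saturation $M^{\rm sat}$ is the preimage of the sum of the finite-dimensional submodules of $F/M$. The quotient $M^{\rm sat}/M$ is finite-dimensional if $M^{\rm sat}$ is finitely generated. It is also finite-dimensional if $F/M$ is perfect, since $F/M$ then has finite-dimensional socle.

### Cohomology

As in [AZ], put
$$\mathcal E^p(N,M)=\varinjlim_s\operatorname{Ext}^p(N_{\ge s},M),\qquad H^p_j(M)=\mathcal E^p(P_j,M).$$
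The groups $\mathcal E^p$ have long exact sequences in both variables. They vanish if either variable is finite-dimensional, and $\mathcal E^3(N,-)=0$ if $N$ has zero socle.

The functor $\operatorname{Ext}^3(-,A)$ is a duality on finite-dimensional modules. Therefore $\varinjlim\operatorname{Ext}^3(P_j/(P_j)_{\ge s},A)$ is the injective hull of $S^{\nu j}$, which is the graded dual of $P_{\nu j}$. For a finitely generated projective $P$ this gives
$$H^0_j(P)=Pe_j,\qquad H^1_j(P)=0,\qquad H^2_j(P)=\operatorname{Hom}(P,P_{\nu j})^*.\tag{2.2}$$
By right exactness the last formula holds for every perfect module.

For perfect $M$, the number $\chi_j(M)=\sum(-1)^p\dim H^p_j(M)$ is finite. It equals $\dim Me_j$ when $\deg j\gg0$.

**Lemma 2.1.** *After replacing $\sigma$ by a power, $m\mapsto\chi_{\sigma^mj}(M)$ is a polynomial of degree at most two, for all $j$ and all perfect $M$.*

*Proof.* Write $[S_j]=\sum_l c_{jl}[P_l]$. The matrix $(c_{jl})$ is inverse to $(\dim A_{jl})$, so it is $\sigma$-invariant. The unique lowest term of this sum is $[P_j]$, and the unique highest term is $-[P_{\nu j}]$. Hence the solutions $u:I\to\mathbb C$ of $\sum_lc_{jl}u(l)=0$ form a finite-dimensional space, on which $\sigma$ acts invertibly.

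The function $\chi_\bullet(P_i)$ is a solution, so $m\mapsto\chi_{\sigma^mj}(P_i)$ is an exponential polynomial. Its values are nonnegative integers for large $m$, with generating function $O(\epsilon^{-3})$. By the theorems of Fatou and Kronecker it is a quasi-polynomial of degree at most two. There are only finitely many $\sigma$-orbits. ∎

Fix such a $\sigma$. Write $w(q)=\sum w_mq^m=(1+q+\dots+q^{L-1})^3$, and define
$$T_n=\bigoplus_jP_j^{\oplus r_jw_{n-\deg j}},\qquad f_M(n)=\sum_p(-1)^p\dim\mathcal E^p(T_n,M).$$
For perfect $M$, Lemma 2.1 shows that $f_M$ is an integer-valued polynomial of degree at most two. For large $n$, its value is the coefficient of $q^n$ in $w\,h_M$. By (B3),
$$f_{P_i}(t)=r_i\,\psi(t-\deg i)+c_i,\qquad \psi(t)=\tfrac a2t^2+bt,\quad a>0,\tag{2.3}$$
where the $c_i$ are bounded.

Extend $r(P_i)=r_i$ additively to perfect modules. Then $h_M=r(M)\eta+O(\epsilon^{-2})$, so $r(M)\ge0$.

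Call a module **thin** if it is perfect of rank zero. For thin $X$ we have
$$f_X(t)=d(X)\,t+f_X(0),\qquad d(X)\in\mathbb Z_{\ge0}.$$
If $d(X)=0$ and $X$ is infinite-dimensional, then $f_X$ is a positive constant.

## 3. Truncations

We need the next construction with coefficients. Let $\mathcal B$ be a $k$-linear abelian category whose objects have finite length. A *$\mathcal B$-valued module* has components $Me_j\in\mathcal B$, and length replaces dimension. Tor, socle, saturation and (2.1) make sense as before.

Call $M$ *admissible* if there is $n_0$ such that $\operatorname{Tor}_p(M,S^j)=0$ whenever $p\ge2$ and $\deg j>n_0$. By (2.1), a saturated submodule of $M$ is then admissible with the same $n_0$. Put
$$G_{p,n}=\bigoplus_{\deg j=n}\operatorname{Tor}_p(M,S^j)\otimes P_j,\qquad \beta_{p,n}=\sum_{\deg j=n}r_j\operatorname{length}\operatorname{Tor}_p(M,S^j),$$
$$\beta_n=\sum_p\beta_{p,n},\qquad \rho_n=\sum_{m\le n}\sum_p(-1)^p\beta_{p,m}.$$

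The bar resolution $\mathsf B$ of $M$ has terms
$$\mathsf B_p=\bigoplus_{\deg i_0<\dots<\deg i_p}Me_{i_0}\otimes A_{i_0i_1}\otimes\dots\otimes A_{i_{p-1}i_p}\otimes P_{i_p}.$$
Let $\mathsf B^{(n)}$ be the finite subcomplex where $\deg i_p\le n$. Then $H_p(\mathsf B^{(n)}/\mathsf B^{(n-1)})=G_{p,n}$.

Let $M$ be admissible and $n\ge n_0$. The complex $\mathsf B/\mathsf B^{(n)}$ has homology only in degrees 0 and 1. Hence $\mathsf B^{(n)}$ resolves a module $M^{(n)}$, and there are exact sequences
$$0\to G_{1,n+1}\to M^{(n)}\to M^{(n+1)}\to G_{0,n+1}\to0 .$$
Let $M^{[n]}$ be the image of the middle map. It surjects onto the submodule of $M$ generated in degrees at most $n$. Its Hilbert series is $\rho'_n\eta+O(\epsilon^{-2})$, where
$$\rho_n'=\rho_n-\beta_{1,n+1}=\rho_{n+1}-\beta_{0,n+1}\ \ge\ 0.\tag{3.1}$$
For ordinary modules, $M^{[n]}$ is perfect of rank $\rho'_n$.

**Lemma 3.1.** *Let $M$ be admissible, and let $s\ge0$ be an integer. Suppose that $h_M\le s\eta+O(\epsilon^{-2})$ and that $\rho'_n\ge s$ for all large $n$. Then $\beta_n=0$ for all large $n$.*

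*Proof.* For $n\ge n_1$, say, write $\rho_n=s+u_n$. By (3.1), $u_n\ge0$ and $\beta_{n+1}\le u_n+u_{n+1}$.

The series $U=\sum_{n\ge n_1}u_nq^n$ converges for $q<1$. Indeed, $\rho_n-\rho_{n-1}\le\beta_{0,n}$ for large $n$, and $\beta_{0,n}$ is at most the $n$th coefficient of $h_M$.

Now use $h_M=\sum_{p,n}(-1)^ph_{G_{p,n}}$ and (B3):
$$h_M=\epsilon\eta\sum_n\rho_nq^n+O\Big(\epsilon^{-1}\sum_n\beta_nq^n\Big)
=s\eta+\big(\epsilon\eta+O(\epsilon^{-1})\big)U+O(\epsilon^{-2}).$$
Since $\epsilon\eta\sim\alpha\epsilon^{-2}$, the hypothesis shows that $U$ is bounded as $q\to1^-$. The $u_n$ are nonnegative integers, so they vanish for large $n$. Hence so do the $\beta_n$. ∎

**Corollary 3.2.** *Let $F$ be perfect.*

*(a) A saturated submodule of $F$ that is not perfect is an increasing union of quotients of perfect modules of rank less than $r(F)$.*

*(b) Submodules and quotients of thin modules are thin.*

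*(c) If $\operatorname{pd}F\le1$, every nonzero thin $X\subset F$ has $d(X)>0$.*

*(d) For each integer $t$, the numbers $f_X(t)$, with $X\subset F$ thin, are bounded above.*

*Proof.* (a) By Lemma 3.1 with $s=r(F)$, we have $\rho'_n<r(F)$ for infinitely many $n$. Use the corresponding modules $M^{[n]}$.

(b) By (a), saturated submodules of a thin module are perfect. Any submodule therefore has finite codimension in its saturation, and so is perfect.

For (c) and (d) we may saturate $X$, which does not change $f_X$. By (2.3),
$$f_X(t)=\sum_n\rho_n\big(\psi(t-n)-\psi(t-n-1)\big)+c,\qquad |c|\le\max_i|c_i|\cdot\sum_n\beta_n,\tag{3.2}$$
with $c$ independent of $t$. In particular $d(X)=a\sum\rho_n$.

In (c), the relation (3.1) holds for all $n$. So $d(X)=0$ forces every $\rho_n$ and $\beta_n$ to vanish, and $X=0$.

In (d), take $n_0$ from $F$. Choose $n_1>n_0$ so that the coefficient of $\rho_n$ in (3.2) is at most $-2\max|c_i|$ for all $n\ge n_1$. Since $\beta_{n+1}\le\rho_n+\rho_{n+1}$, these terms absorb the contribution of all $\beta_n$ with $n>n_1$. The remaining terms involve only Tor groups in degrees at most $n_1$. By the bar resolution, their dimensions are bounded in terms of $F$. ∎

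## 4. An ample curve

Let $\mathcal N$ be the class of modules that are unions of thin submodules. Its finitely generated members are thin. By Corollary 3.2(b), it is closed under submodules, quotients and increasing unions. It is also closed under extensions, because the kernel of a surjection from a finitely generated module onto a perfect one is finitely generated.

Write $\overline M$ for the image of $M$ in the Serre quotient by $\mathcal N$. From now on, $\mathcal B$ is the category of finite-length objects of this quotient.

**Lemma 4.1.** *If $F$ is perfect, then $\overline F$ has length at most $r(F)$.*

*Proof.* We use induction on $r(F)$, the case $r(F)=0$ being clear. Represent a proper subobject of $\overline F$ by a saturated submodule $M$. If $M$ is perfect, then $r(M)<r(F)$, because $F/M\notin\mathcal N$. Otherwise Corollary 3.2(a) writes $M$ as an increasing union of modules whose images have length less than $r(F)$, and these images stabilize. In both cases $\overline M$ has length less than $r(F)$. ∎

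**Proposition 4.2.** *For every $n\ll0$ there are $n'<n$ and an injective map $\phi:T_n\to T_{n'}$ with thin cokernel.*

*Proof.* Define a $\mathcal B$-valued **left** module $V$ by $e_iV=\overline{P_i}$ for $\deg i\le0$, and $e_iV=0$ otherwise. The word "far" will mean $\deg i\ll0$. The resolutions of the modules $S_i$ become exact in $\mathcal B$. So $V$ has zero socle, and $\operatorname{Tor}_*(S_i,V)=0$ for far $i$.

*Step 1: saturated submodules of $V$.* Let $N\subset V$ be saturated. It is admissible, and $h_N=O(\epsilon^{-1})$ by Lemma 4.1. Apply Lemma 3.1 to $A^{\rm op}$ with $s=0$. It shows that only finitely many of the objects $\operatorname{Tor}_p(S_i,N)$ are nonzero.

Thus $N$ is generated in finitely many degrees, and the length of $e_iN$ is a fixed finite integer combination of the functions $i\mapsto\dim A_{ij}$. This length is bounded, so by Lemma 2.1 it is $\sigma$-invariant for far $i$. Consequently the length of $T_n\otimes_AN$ is independent of $n\ll0$.

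This constant strictly increases along strict inclusions $N\subsetneq N'$ of saturated submodules, because $N'/N$ has zero socle. So $V$ has a finite maximal chain of saturated submodules. Let $W^1,\dots,W^m$ be its successive quotients. They have two properties.

- There is $n_*\le0$ such that the length $l_\gamma$ of $T_n\otimes W^\gamma$ is constant for $n\le n_*$.
- Every nonzero submodule of $W^\gamma$ agrees with $W^\gamma$ in far degrees. Indeed, its saturation is $W^\gamma$ by maximality, and $W^\gamma$ is generated in finitely many degrees.

*Step 2: constructing $\phi$.* We claim that for $n\le n_*$ and any subobjects $U^\gamma\subset T_n\otimes W^\gamma$, some map $\phi:T_n\to T_{n'}$ with $n'<n$ is injective on $U=\bigoplus U^\gamma$.

We use induction on the length of $U$. Obtain $U_0$ from $U$ by replacing one nonzero $U^\gamma$ with a maximal subobject. Repeated use of the inductive hypothesis gives maps $\phi_s:T_n\to T_{n_s}$ with $n>n_1>n_2>\cdots$, each injective on $U_0$, such that $\phi_{s+1}$ factors through $\phi_s$.

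If $\phi_1$ is injective on $U$, we are done. Otherwise its kernel on $U$ is a simple object $K\subset U^\gamma$. Then $U=U_0\oplus K$, and every $\phi_s$ kills $K$.

The coordinates of $K$ generate a nonzero submodule of $W^\gamma$. So for large $s$, the images of $K$ under all maps $T_n\to T_{n_s}$ sum to $T_{n_s}\otimes W^\gamma$. This object has length $l_\gamma$, which exceeds the length of $U_0^\gamma$. We can therefore choose $\xi:T_n\to T_{n_s}$ with $\xi(K)\not\subset\phi_s(U_0)$.

The morphism $u=(\phi_s,\xi)$ on $U_0\oplus K$ is then injective. Putting $v=(\xi,0)$, we have
$$(\phi_s+t\xi)|_U=(u+tv)\circ\operatorname{diag}(1,t)\qquad(t\in k^\times).$$
The kernels of the maps $u+tv$, for distinct $t$, form a direct sum. Indeed, given a relation $\sum x_t=0$ among them, apply $v$ and cancel $u$ to get $\sum t^{-1}x_t=0$; then iterate and use Vandermonde. Since $U$ has finite length and $k$ is infinite, some $\phi_s+t\xi$ is injective on $U$. This proves the claim.

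*Step 3: conclusion.* Take $U^\gamma=T_n\otimes W^\gamma$ for all $\gamma$. Then $\overline\phi:\overline{T_n}\to\overline{T_{n'}}$ is injective. The two objects have the same length, so $\overline\phi$ is an isomorphism.

The cokernel of $\phi$ is finitely generated and lies in $\mathcal N$, so it is thin. Hence $K=\ker\phi$ is perfect. It also lies in $\mathcal N$, so it is thin.

By (2.2), $H^1_j(K)$ is a quotient of $H^0_j(\operatorname{im}\phi)\subset T_{n'}e_j$, which vanishes for $\deg j\ll0$. Thus $f_K(t)\ge0$ for $t\ll0$, which forces $d(K)=0$. Corollary 3.2(c) gives $K=0$. ∎

## 5. Noetherianity

Fix a map $\phi:T_n\to T_{n'}$ as in Proposition 4.2, and put $C=\operatorname{coker}\phi$.

**Proposition 5.1.** *Let $F$ be perfect. Every thin $X\subset F$ satisfies*
$$(n-n')\,d(X)\le\dim\mathcal E^1(C,F)<\infty.\tag{5.1}$$
*Moreover, the thin submodules of $F$ satisfy the ascending chain condition.*

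*Proof.* First we find an integer $t_0$ such that $f_Q(t_0)>0$ for every infinite-dimensional quotient $Q$ of every $C_{\ge s}$. We have $f_Q=f_C-f_{C'}$ for some $C'\subset C$. So Corollary 3.2(d) gives $f_Q(0)\ge-c_0$ for a uniform integer $c_0\ge0$. Either $d(Q)\ge1$ or $f_Q$ is a positive constant. Hence $t_0=c_0+1$ works.

By Corollary 3.2(d), there is a thin module $X^+$ with $X\subset X^+\subset F$ for which the integer $f_{X^+}(t_0)$ is maximal. Then
$$\mathcal E^0(C,F/X^+)=0.$$
Otherwise some map $C_{\ge s}\to F/X^+$ would have infinite-dimensional image, and the preimage of that image in $F$ would contradict maximality. It follows that $\mathcal E^1(C,X^+)$ embeds in $\mathcal E^1(C,F)$.

Since $\operatorname{pd}C\le1$, the module $C$ has zero socle, and $\mathcal E^3(C,-)=0$. The resolution of $C$ now gives
$$-\dim\mathcal E^1(C,X^+)\le\sum_p(-1)^p\dim\mathcal E^p(C,X^+)=f_{X^+}(n')-f_{X^+}(n)=-(n-n')\,d(X^+).$$
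As $d(X)\le d(X^+)$, this proves (5.1).

In an ascending chain of thin submodules, $d$ is therefore eventually constant. From then on, the polynomials $f_X$ increase by nonnegative integer constants, so they stabilize by Corollary 3.2(d). The rest of the chain lies between a single $X$ and $X^{\rm sat}$, and $X^{\rm sat}/X$ is finite-dimensional. ∎

**Proof of Theorem A(1).** Call a perfect module *good* if all its submodules are perfect. It suffices to check this for saturated submodules. Quotients of good modules are good. We prove that every perfect $F$ is good, by induction on $r(F)$.

Suppose that $M\subset F$ is saturated and not perfect. By Corollary 3.2(a) and induction, $M$ is an increasing union of good submodules $M_s$.

If some $M_s$ has positive rank, then $F/M_s$ is good by induction. So $M/M_s$ is perfect, and hence so is $M$. If every $M_s$ is thin, the chain stabilizes by Proposition 5.1, and again $M$ is perfect. Both cases are contradictions.

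Thus every submodule of $P_i$ is finitely generated. The same argument applies to $A^{\rm op}$. ∎

**Corollary 5.2.** *The module $P_i$ has no nonzero thin submodule.*

*Proof.* Choose $\phi$ with $n<\deg i$. By (2.2), $\mathcal E^0(T_n,P_i)=0$ and $\mathcal E^1(T_{n'},P_i)=0$. Hence $\mathcal E^1(C,P_i)=0$. Apply (5.1) and Corollary 3.2(c). ∎

This proves Theorem A(3). The image of a nonzero map $P_j\to P_i$ has positive rank. So if $r_j=1$, its kernel is thin, and therefore zero.

## 6. The Auslander and Cohen–Macaulay conditions

All finitely generated modules are now perfect. Write $\mathsf E^pM=\operatorname{Ext}^p(M,A)$. Write $\dim M$ for the GK dimension, which is the order of the pole of $h_M$ at $q=1$.

**Lemma 6.1.** *$\mathsf E^0M=0$ if and only if $M$ is thin.*

*Proof.* One direction is Corollary 5.2. Suppose that $r(M)>0$, and let $N$ be the quotient of $M$ by its largest thin submodule.

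For every $\phi$ in Proposition 4.2 we have $\mathcal E^0(C,N)=0$, so $\mathcal E^0(T_{n'},N)$ embeds in $\mathcal E^0(T_n,N)$. Iterating, $\dim_k\mathcal E^0(T_n,N)$ stays bounded along a sequence $n\to-\infty$. But $f_N(n)\to+\infty$. Hence some $H^2_j(N)=\operatorname{Hom}(N,P_{\nu j})^*$ is nonzero. ∎

**Proof of Theorem A(2).** The module $\mathsf E^3M$ is finite-dimensional, since modules with zero socle have projective dimension at most two. In particular $\mathsf E^p\mathsf E^3M=0$ for $p<3$. The biduality spectral sequence $\mathsf E^p\mathsf E^{p'}M\Rightarrow M$ therefore shows that:

- $\mathsf E^0\mathsf E^2M=0$;
- $\mathsf E^1\mathsf E^2M$ is finite-dimensional;
- $\mathsf E^0\mathsf E^1M$ is filtered by subquotients of $\mathsf E^2\mathsf E^2M$ and $\mathsf E^3\mathsf E^3M$.

By Lemma 6.1, $\mathsf E^2M$ is thin for every $M$, on either side. So $\mathsf E^0\mathsf E^1M$ is thin. It embeds in a projective module, so it is zero. Thus $\mathsf E^1M$ is thin as well.

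For thin $N$, dualizing a resolution and using (2.3) gives
$$d(\mathsf E^1N)-d(\mathsf E^2N)=\kappa\,d(N)\tag{6.1}$$
for a constant $\kappa>0$. Taking $N=\mathsf E^2M$, whose $\mathsf E^1$ is finite-dimensional, we get $d(\mathsf E^2M)=0$. Altogether, $\dim\mathsf E^pM\le3-p$.

Next, suppose that $\dim M\le1$. Then (6.1) gives $d(\mathsf E^1M)=0$. Since $\mathsf E^0M=0$, the module $\mathsf E^1M$ embeds in the cokernel of an injective map of projectives. It therefore vanishes by Corollary 3.2(c). Together with Lemma 6.1 and regularity, this proves that $\mathsf E^pM=0$ for $p<3-\dim M$.

Finally, $M$ is filtered by subquotients of the modules $\mathsf E^p\mathsf E^pM$, which have dimension at most $3-p$. So $\mathsf E^pM\ne0$ for some $p\le3-\dim M$. ∎

## 7. Verifying the hypothesis

**Proof of Corollary C.** Take $I=\{1,\dots,m\}\times\mathbb Z$ and $A_{(x,s),(y,t)}=e_xR_{t-s}e_y$, with $\deg(x,s)=s$. This algebra is regular by [RR1, Theorem 1.5]. A graded ring that is graded noetherian is noetherian, so it remains to check (B3).

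For $m=1$, take $r=1$. Then (B3) just says that the rational Hilbert series of $R$ has a pole of order three at $q=1$.

In the second case, let $J$ be the incidence matrix. By [RR2, Theorems 1.1 and 1.3], the matrix Hilbert series is
$$H(q)=(1-Jq+\Pi J^{T}q^{\ell-1}-\Pi q^\ell)^{-1}.$$
Here $\Pi$ is a permutation matrix commuting with $J$, the integer $\ell$ is 3 or 4, and $J$ has spectral radius $6-\ell$.

Since $J$ is normal and its quiver is connected, $J$ is irreducible. Its Perron eigenvector $r$ can be chosen integral, is shared with $J^T$, and is fixed by $\Pi$. Hence
$$H(q)r=H(q)^Tr=\frac{r}{(1-q)^3(1+q)^{\ell-3}},$$
which gives (B3). ∎

**Algebras of del Pezzo type are balanced.** Put
$$r_i=\operatorname{rk}E_{-i},\qquad \mu_i=-K_Z\cdot c_1(E_{-i})/r_i,\qquad \sigma i=i+\ell .$$
For $i<j<i+\ell$ we have $\chi(E_{-i},E_{-j})=0$. Riemann–Roch then gives $\dim A_{ij}=r_ir_j(\mu_i-\mu_j)$. Also $\mu_{i+\ell}=\mu_i-K_Z^2$. Thus $\mu$ is nonincreasing, and $A_{ij}\ne0$ with $i\ne j$ implies $\mu_j<\mu_i$. Taking $\deg$ to be a positive integral multiple of $-\mu$ that clears denominators, we obtain (B1) and (B2).

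The component of $c_1(E_i)/\operatorname{rk}E_i$ orthogonal to $K_Z$ is periodic in $i$, and so is the discriminant of $E_i$. So for $j\ge i$, Riemann–Roch gives
$$\dim A_{ij}=r_ir_j\,\frac{(\mu_i-\mu_j)(\mu_i-\mu_j+K_Z^2)}{2K_Z^2}+O(1).\tag{7.1}$$
The function $n\mapsto\sum_{\deg j=n}r_j^2$ is periodic. A periodic function of mean zero, multiplied by a polynomial, has bounded Abel sums. Hence (7.1) implies (B3) on both sides.

This proves the first sentence of Theorem B.

## 8. The anticanonical divisor

Let $A$ be of del Pezzo type. The proof of Lemma 2.1 shows that $\nu$ is determined by the Hilbert function. So $\nu i=i+\ell$, as for the algebra of the helix itself [OU1].

Since $A$ is noetherian, the $\mathcal E^p$ are the Ext groups of $\operatorname{qgr}A$. By (2.2) and the resolutions of the simple modules, any $\ell$ consecutive $P_i$ form a full strong exceptional collection. Thus
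$$D^b(\operatorname{qgr}A)\simeq D^b(\Lambda),\qquad \Lambda=\bigoplus_{0\le i,j<\ell}A_{ij}.$$
Restricting the resolutions of the simple modules shows that $\operatorname{gldim}\Lambda\le2$.

Let $\mathbb S$ be the Serre functor. With respect to the collection $P_j,\dots,P_{j+\ell-1}$, both $\mathbb SP_j$ and $P_{j+\ell}[2]$ correspond to the simple module at $j$. So $\Theta=\mathbb S^{-1}[2]$ sends $P_j$ to $P_{j-\ell}$, and this defines the automorphism $\theta$. By (2.2), $\Theta$ is given by a $\Lambda$-bimodule in cohomological degree zero.

For any directed algebra $\Lambda$, write
$$\mathsf H^p(\Lambda)=\operatorname{Ext}^p(\mathrm{id},\Theta)=\operatorname{Ext}^{p+2}_{\Lambda^e}(\Lambda^*,\Lambda).$$
Ext groups between functors are always taken between their kernels.

**Proposition 8.1.** $\mathsf H^0(\Lambda)\ne0$.

*Proof.* *Step 1: an irreducible family.* Let $\Gamma$ be the Cartan matrix of $\Lambda$. Consider any directed algebra with Cartan matrix $\Gamma$ and global dimension at most two. After adding redundant arrows, together with relations killing them, it has a presentation with arrow matrix $Q_1=\Gamma-1$ and relation matrix $Q_2$, where $\Gamma^{-1}=1-Q_1+Q_2$.

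The tuples of relations of this shape form an affine space. By the Golod–Shafarevich inequality, each resulting algebra has Cartan matrix at least $\Gamma$ entrywise. The locus $\mathcal R$ where equality holds is therefore open and irreducible, and it carries a flat family of algebras.

The bar resolutions are finite, so $\mathsf H^*$ is computed by a bounded complex of vector bundles on $\mathcal R$. It suffices to find one point where $\mathsf H^0\ne0$ and $\mathsf H^{\pm1}=0$. Then $\mathsf H^0\neq0$ near that point, and hence everywhere by upper semicontinuity.

*Step 2: an elliptic point.* Choose a smooth curve $Y\in|-K_Z|$. For $0\le i<\ell$, put $\mathcal V_i=E_{-i}|_Y\otimes\mathcal L_i$, with $\mathcal L_i\in\operatorname{Pic}^0Y$ general.

When all $\mathcal L_i$ are trivial, Serre duality on $Z$ shows that the $\mathcal V_i$ are simple and that restriction preserves $\operatorname{Ext}^*(E_{-j},E_{-i})$ for $i<j$. By openness, the directed algebra $\Lambda'$ of the $\mathcal V_i$ has Cartan matrix $\Gamma$ and global dimension at most two. So it occurs in $\mathcal R$.

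The $\mathcal V_i$ are stable and have at least two different slopes, so they split-generate $D^b(Y)$. Let $\iota^*:D^b(\Lambda')\to D^b(Y)$ send the indecomposable projectives to the $\mathcal V_i$, and let $\iota_*$ be its right adjoint. By [OU1], there are exact triangles
$$\Theta^{-1}\to\mathrm{id}\to\iota_*\iota^*,\qquad \iota^*\iota_*\to\mathrm{id}\to\Psi,$$
where $\Psi$ is an autoequivalence, namely the composite of the spherical twists in the $\mathcal V_i$. The triangle identity for the adjunction gives $\iota^*\Theta\cong\Psi^{-1}[2]\,\iota^*$.

Write the class of a point of $Z$ as $\sum m_i[E_{-i}]$. Both this class and $\iota_*\mathcal O_y$ have dimension vector $(r_i)$, so
$$[\Psi\mathcal O_y]=[\mathcal O_y]-\sum m_i[\mathcal V_i].$$
The last sum vanishes when the $\mathcal L_i$ are trivial. In general it has rank and degree zero and determinant $\tau=\bigotimes\mathcal L_i^{m_ir_i}$. By generality, $2\tau\ne0$.

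The object $\Psi\mathcal O_y$ has only scalar endomorphisms, so it is a shifted sheaf. Its class shows that it is a shift of $\mathcal O_{y-\tau}$. Therefore the kernels of $\Psi$, $\mathrm{id}$ and $\Psi^{-1}$ have pairwise disjoint supports. By adjunction,
$$\operatorname{Ext}^*(\mathrm{id},\iota_*\iota^*\Theta)=\operatorname{Ext}^*(\iota^*\iota_*,\Psi^{-1}[2])=0,$$
$$\operatorname{Ext}^*(\mathrm{id},\iota_*\iota^*)=\operatorname{Ext}^*(\iota^*\iota_*,\mathrm{id})=HH^*(Y).$$

The first equality gives $\mathsf H^*(\Lambda')\cong HH^*(\Lambda')$. In particular $\mathsf H^{-1}=0$ and $\mathsf H^0\ne0$.

The second gives an injection $HH^1(\Lambda')\to HH^1(Y)$, because
$$\operatorname{Ext}^1(\mathrm{id},\Theta^{-1})=\operatorname{Ext}^{-1}_{\Lambda'^e}(\Lambda',\Lambda'^*)=0.$$
A class in the image acts by zero on each $\mathcal V_i$, since projective modules have no self-extensions. On the other hand, the action of $(u,v)\in H^1(\mathcal O_Y)\oplus H^0(T_Y)=HH^1(Y)$ on a bundle $\mathcal V$ has trace $\operatorname{rk}(\mathcal V)\,u\pm v\lrcorner\,c_1(\mathcal V)$. Two different slopes force $u=v=0$. Hence $\mathsf H^1(\Lambda')=0$. ∎

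**End of the proof of Theorem B.** Choose an eigenvector $g\in\mathsf H^0(\Lambda)$ for conjugation by $\Theta$. It gives maps $g_i:P_i\to P_{i-\ell}$, not all zero. They satisfy $g_ia=\theta(a)g_j$ for $a\in A_{ij}$, and $\theta(g_i)$ is a nonzero scalar multiple of $g_{i-\ell}$.

It remains to prove that each $U_i=\ker g_i$ is zero. Write $M(s)$ for the twist of $M$ by $\theta^s$, so that $P_i(s)=P_{i-s\ell}$ and $U_i(s)=U_{i-s\ell}$.

An element $x\in P_ie_l$ lies in $U_i$ exactly when $x\,\theta^{-1}(g_l)=0$. Module maps preserve this condition. Therefore
$$\operatorname{Hom}(U_j,P_i(s))=\operatorname{Hom}(U_j,U_i(s)).\tag{8.1}$$

Since $U_j$ is a second syzygy, $\operatorname{Ext}^{>0}(U_j,A)$ is finite-dimensional. Let $M$ be finitely generated. Resolving $M$ by projectives gives $\operatorname{Ext}^{>0}(U_j,M(s))=0$ for $s\gg0$. By (7.1),
$$\dim\operatorname{Hom}(U_j,M(s))=\tfrac12K_Z^2\,r(U_j)\,r(M)\,s^2+O(s).$$

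Suppose that some $U_j$ is nonzero. Then $r(U_j)>0$ by Corollary 5.2, so (8.1) gives $r(U_i)=r_i$ for every $i$. The image of every $g_i$ is then thin, and hence zero by Corollary 5.2. This contradicts $g\ne0$. ∎
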